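\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\bS{\mathbb{S}}
\newcommand\eps{\varepsilon}
\newcommand\core{\mathfrak{c}}
\newcommand\Sh{\operatorname{Sh}}
\newcommand\msh{\operatorname{\mu sh}}
\newcommand\ms{\operatorname{SS}}
\newcommand\msif{\operatorname{SS}^{\infty}}
\newcommand\pr{\operatorname{pr}}
\newcommand\colim{\operatorname*{colim}}

\begin{document}

\title[Sheaves and flexibility in microlocal geometry]{\textbf{Sheaves and flexibility in microlocal geometry}\\ \vspace{3mm}{\footnotesize -- An approach by generating families --}}
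\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that sheaves of spectra are the only obstruction to looseness after stabilization. A closed Legendrian $\Lambda\subseteq\RR^{2n+1}$ carries no nonconstant sheaf of spectra if and only if $\Lambda\times\RR^k$ is loose for some $k$, and the same holds stratum by stratum for singular isotropics. It follows that a stably framed Weinstein manifold $X$ has no nonzero microsheaves of spectra if and only if $X\times T^*S^j$, for large $j$, becomes flexible after attaching framed subcritical handles. In particular, a Weinstein structure on $\RR^{2n}$ without microsheaves becomes standard after multiplication by $T^*S^j$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and background}
This paper concerns the border between the flexible and the rigid parts of symplectic topology. On one side are Murphy's loose Legendrians \cite{Mu1} and the flexible Weinstein manifolds of Cieliebak--Eliashberg \cite{CE}, which are classified by homotopical data. On the other side are the Legendrians $\Lambda\subseteq S^*M$ that occur as microsupports of sheaves. By Ganatra--Pardon--Shende \cite{GPS}, the category $\Sh_\Lambda(M)$ models a partially wrapped Fukaya category, so it also accounts for the basic holomorphic curve invariants. The two sides are disjoint, because no sheaf is singular along a zigzag \cite{STZ}. The question is whether anything lies between them: does the absence of sheaves imply flexibility?

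Naive statements of this kind are false. Sivek \cite{Si} found Legendrian knots with vanishing contact homology which cannot be destabilized. Murphy--Siegel \cite{MS} found nonflexible Weinstein manifolds with vanishing symplectic cohomology. The closest positive result we know is due to Murphy \cite{Mu2}, who showed that sheaves detect looseness for subcomplexes of the links of linear arboreal singularities.

Our starting point is the work of Kuo--Li \cite{KL2} on K\"unneth formulae, duality and kernels for $\Sh_\Lambda(M)$. Two features of their theory suggest the right statement. First, by the K\"unneth formula, the category is unchanged when $\Lambda$ is replaced by $\Lambda\times\RR^k$, so sheaves are invariants of the \emph{stabilized} geometry. Second, the theory works with coefficients in spectra, which are universal. The idea that spectral wrapped categories should govern stabilized Weinstein geometry is advocated by Lazarev--Sylvan--Tanaka \cite{LST}. We show that, as far as flexibility is concerned, they do.

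\subsection{Results and corollaries}
Unless we say otherwise, sheaves take values in spectra, with no finiteness or boundedness condition. We regard $\RR^{2n+1}=J^1\RR^n$, $n\geq1$, as an open subset of $S^*\RR^{n+1}$. For $Z\subseteq J^1\RR^n$ and a manifold $N$, we write $Z\times N\subseteq J^1(\RR^n\times N)$ for the product with the zero section of $T^*N$.

\begin{theorem}\label{thm:smooth}
Let $\Lambda\subseteq J^1\RR^n$ be a closed Legendrian submanifold, possibly disconnected. The following are equivalent.
\begin{enumerate}
\item Every sheaf in $\Sh_\Lambda(\RR^{n+1})$ is constant.
\item For some $k$, the Legendrian $\Lambda\times\RR^k\subseteq J^1\RR^{n+k}$ is a loose link.
\end{enumerate}
\end{theorem}

This is a special case of a statement about singular sets. Call $Z\subseteq J^1\RR^n$ \emph{thin} if it is covered by countably many submanifolds of dimension at most $n$. Subanalytic isotropics and cores of Weinstein hypersurfaces are thin. A point $p\in Z$ is \emph{regular} if $Z$ is a Legendrian submanifold near $p$. We say that $Z$ is \emph{stably loose at $p$} if, for every neighborhood $U$ of $p$ in $Z$, some $Z\times\RR^k$ has a loose chart which meets it only in $U\times\RR^k$.

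\begin{theorem}\label{thm:main}
Let $Z\subseteq J^1\RR^n$ be compact and thin, and let $p\in Z$ be regular. The following are equivalent.
\begin{enumerate}
\item No sheaf in $\Sh_Z(\RR^{n+1})$ has $p$ in its microsupport.
\item $Z$ is stably loose at $p$.
\end{enumerate}
\end{theorem}

The new implication is $(1)\Rightarrow(2)$, and its proof uses no $h$-principle. Combining it with Murphy's $h$-principle gives a classification, and combining it with the nilpotence theorem reduces the coefficients that have to be tested.

\begin{corollary}\label{cor:isotopy}
Let $\Lambda,\Lambda'\subseteq J^1\RR^n$ be formally isotopic closed Legendrians which carry only constant sheaves. Then $\Lambda\times N$ and $\Lambda'\times N$ are Legendrian isotopic for every closed connected manifold $N$ of sufficiently large dimension.
\end{corollary}

\begin{corollary}\label{cor:chromatic}
Theorems \ref{thm:smooth} and \ref{thm:main} remain true if in (1) we only consider sheaves of $MU$-modules. They also remain true if we only consider sheaves of modules over the Morava $K$-theories $K(h)$, for all primes and all $0\leq h\leq\infty$.
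\end{corollary}

We turn to Weinstein manifolds, always of finite type. A \emph{framing} of $X$ is a stable complex trivialization of $TX$. It determines a category $\msh(X)$ of microsheaves of spectra on the core $\core_X$ \cite{Sh,NS}.

\begin{theorem}\label{thm:weinstein}
Let $X$ be a framed Weinstein manifold. The following are equivalent.
\begin{enumerate}
\item $\msh(X)=0$.
\item For some $j$, or equivalently for all large $j$, one can attach subcritical handles to $X\times T^*S^j$, extending the framing, so that the result is Weinstein homotopic to a flexible manifold.
\end{enumerate}
If $X$ is contractible, no handles are needed in (2).
\end{theorem}

\begin{corollary}\label{cor:ball}
Let $X$ be a Weinstein manifold whose underlying domain is diffeomorphic to a $2n$-ball. Then $\msh(X)=0$ if and only if $X\times T^*S^j$ is Weinstein deformation equivalent to $\CC^n\times T^*S^j$ for all large $j$.
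\end{corollary}

\begin{remark}
The results are stable, and we obtain no bound on $k$ or $j$. One should not expect to omit the subcritical handles in Theorem \ref{thm:weinstein} in general: the examples of \cite{MS} are detected by twisted coefficients, and the handles remove the cohomology classes by which one can twist. For the same reason we work in the contractible manifold $J^1\RR^n$. We do not treat twisted sheaves on other manifolds.
\end{remark}

Finally, we outline the argument. Condition (1) says that the identity of the object $D$ linking $Z$ at $p$ becomes null after wrapping. In Section \ref{sec:wrap} we realize the wrapping and the nullhomotopy by functions of finitely many variables. The cone of $\mathrm{id}_D$ can be cancelled in one way, and the cone of the zero map in another. In Section \ref{sec:zigzag} these two cancellations become two cusps of opposite type, and the nullhomotopy becomes the strand that joins them. This is a zigzag. Section \ref{sec:weinstein} treats Weinstein manifolds. For other recent work on generating functions and sheaves, which we do not use, see Courte--Shende \cite{CS}.

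\section{Microlocal sheaf theory and loose Legendrians}

We fix conventions and prove the preliminary lemmas on sheaves and on fronts.

\subsection{Microsupport of sheaves}
We give $J^1\RR^n$ the coordinates $(x,\xi,t)$ and the contact form $dt-\xi\,dx$. The point $(x,\xi,t)$ corresponds to the covector $(x,t;\xi,\tau)$ with $\tau=-1$. The \emph{front} of a subset is its projection to the $(x,t)$-space.

The microlocal theory of Kashiwara--Schapira \cite{KS} applies to sheaves of spectra by \cite{RS}; see \cite[Section 2]{KL2}. A closed bound on the microsupport is preserved by limits and colimits. Contact isotopies act on sheaves and transport their microsupports \cite{GKS,Ku}. For $F\in\Sh_Z(\RR^{n+1})$, the condition $p\in\msif(F)$ is locally constant on the regular locus of $Z$.

For continuous functions $h_0\leq h_1$ on $\RR^n$ we call $L=\{h_0(x)\leq t<h_1(x)\}$ a \emph{lens}, following \cite{GV}. It is \emph{$(\rho,\delta)$-close} to $q=(x_0,\xi_0,t_0)$ if both functions $h_i(x)-\xi_0\cdot x$ are $\rho$-Lipschitz and $L$ lies in the $\delta$-ball about $(x_0,t_0)$.

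\begin{lemma}[{\cite[Proposition 5.1.1]{KS}}]\label{lem:lens}
Let $\rho,\delta>0$. If $\Gamma_c(L;G)=0$ for all lenses $L$ which are $(\rho,\delta)$-close to $q$, then $q\notin\msif(G)$.
\end{lemma}

Indeed, the test sets of the cited proposition are the translates of the cone $\{t\geq\xi_0\cdot x+\rho|x|\}$ with vertex near $(x_0,t_0)$, truncated just above that point by a hyperplane of slope $\xi_0$.

\begin{lemma}\label{lem:horizontal}
Let $Z\subseteq J^1\RR^n$ be compact and suppose $\msif(G)\subseteq Z\cup\{\tau=0\}$. Then there is a sheaf $G'$ with $\msif(G')=\msif(G)\cap Z$.
\end{lemma}

\begin{proof}
Let $\pi(x,t)=x$, and let $G'$ be the cofiber of $\pi^*\pi_*G\to G$. The microsupports of $G$ and $G'$ agree away from $\{\tau=0\}$. Choose $T$ with $Z\subseteq\{t>-T\}$. On $\{t<-T\}$ the sheaf $G$ is pulled back from $\RR^n$. As $\ms(G)\subseteq\{\tau\leq0\}$, sections over $U\times(-\infty,-T)$ extend uniquely to $U\times\RR$ \cite[Section 5.2]{KS}. Hence $G'=0$ on $\{t<-T\}$.

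Let $h=\tau\chi(\xi,\tau)$, where $\chi$ is homogeneous of degree zero, equal to $1$ near $\{\tau=0\}$ and to $0$ near $Z$. The function $h$ vanishes on $\ms(G')$ and is preserved by its own flow. The microsupport estimate of \cite{GKS} then shows that the family of sheaves obtained from $G'$ by this flow is constant in time. So $\msif(G')$ is invariant under the flow. On $\{\tau=0\}$ the flow is translation in $t$. Since $G'$ vanishes for $t<-T$, the set $\msif(G')\cap\{\tau=0\}$ is empty.
\end{proof}

\begin{lemma}\label{lem:normal}
Let $Z\subseteq J^1\RR^n$ be closed, thin and proper over $\RR^n$, and let $p\in Z$ be regular. After a compactly supported contact isotopy and a translation in $(x,t)$, we have $p=0$, and there are $r_0>0$ and $0<\eps<1/10$ with
\begin{equation}\label{eq:normal}
Z\cap\{|x|\leq r_0,\ |t|\leq10\eps\}=\{|x|\leq r_0,\ \xi=0,\ t=0\}.
\end{equation}
\end{lemma}

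\begin{proof}
By the Legendrian neighborhood theorem and the contact disc theorem, we may assume that $p=0$ and that $Z$ is the zero section in an open ball $V$ about $p$. The front of $Z\setminus V$ is closed and has measure zero. Choose a small vector $(x_1,t_1)$ outside it. Apply a $C^1$-small contact isotopy supported in $V$ which near $p$ is the translation by $(x_1,t_1)$. The set $Z\cap V$ remains a graph, so $p$ is now the only point of $Z$ over $(x_1,t_1)$. Translate this point to the origin. Properness gives \eqref{eq:normal}.
\end{proof}

\subsection{Loose charts}
Let $Y$ be a closed subset of a contact manifold of dimension at least five. A \emph{loose chart} for $Y$ is a compact set $R$ such that $(R,R\cap Y)$ is contactomorphic to Murphy's model \cite{Mu1}, \cite[Section 7.7]{CE}. This model is the product of a zigzag in a three-dimensional cube with the zero section in a sufficiently large box in $T^*\RR^N$. If $Y$ has a loose chart $R$, then $R\times T^*\RR$ contains a loose chart for $Y\times\RR$. A link is loose if its components have disjoint loose charts, each disjoint from the other components.

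Now let $Y\subseteq J^1(\RR^N_w\times\RR_a)$ with $N\geq1$. Suppose that over a box
$$\{|w|<\delta,\ a_-<a<a_+,\ t_-(w,a)<t<t_+(w,a)\}$$
the set $Y$ is a smooth Legendrian whose front meets each slice $\{w=\mathrm{const}\}$ in a zigzag. By this we mean three graphs without crossings, joined by two cusps, running from $a=a_-$ to $a=a_+$. Then $Y$ has a loose chart over the box. This is the standard source of loose charts: isotopy extension makes the zigzag independent of $w$ near $w=0$, and the size condition holds because the cotangent fibers in the $w$-direction are unbounded.

We will only control a thin neighborhood of the middle strand. The next lemma says that this is enough. It is a version of a criterion of Casals--Murphy \cite{CM}.

\begin{lemma}\label{lem:stretch}
Let $Y\subseteq J^1(\RR^N\times\RR)$ be closed and proper over $\RR^N\times\RR$. Let $\Gamma$ be the graph of a continuous function on $\{w=0,\ 0\leq a\leq1\}$. Suppose that over a neighborhood $O$ of $\Gamma$ the set $Y$ is a smooth Legendrian whose front consists of exactly three graphs:
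\begin{enumerate}
\item a middle sheet containing $\Gamma$, defined for $a_0(w)\leq a\leq a_1(w)$, where $a_0,a_1$ are smooth, $a_0(0)=0$ and $a_1(0)=1$;
\item an upper sheet, joined to it by a cusp edge over $a=a_0(w)$;
\item a lower sheet, joined to it by a cusp edge over $a=a_1(w)$.
\end{enumerate}
Then $Y$ has a loose chart which meets $Y$ only in these sheets.
\end{lemma}

\begin{proof}
By a diffeomorphism of the base, assume $a_0=0$ and $a_1=1$ near $w=0$. We may assume that $O$ meets each vertical line in an interval. Choose $\delta$ so small that the wedge between the middle and the upper sheet over $\{|w|\leq\delta,\ 0\leq a\leq\delta\}$ lies in $O$, and likewise for the lower wedge.

Over $P=\{|w|\leq\delta,\ \delta/4\leq a\leq1+\delta\}$, decreasing $\delta$ if necessary, choose a smooth graph $t=s(w,a)$ in $O$. We take it disjoint from the front and just above the middle sheet, with no other sheet in between. Let $v\,\partial_a$ be a vector field supported in the interior of $P$ whose time one flow takes $a=\delta/2$ to $a=1+\delta/2$ for small $|w|$.

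The vector field $v(\partial_a+\partial_as\,\partial_t)$ preserves $t-s$ and lifts to a contact vector field. Multiply its contact Hamiltonian by a function of $t-s$ which passes from $0$ to $1$ in a thin layer about the graph of $s$, disjoint from the front. The resulting isotopy slides the part of $Y$ above this graph and fixes the part below it. By properness, we can cut it off to have compact support without changing its effect on $Y$.

For small $|w|$, the upper sheet now extends over $0\leq a\leq1+\delta/2$. The wedge below it has been stretched with it, and still contains no other part of the front. Do the same on the other side, so that the lower sheet extends over $-\delta/2\leq a\leq1$. A small neighborhood of the region between the upper and the lower sheet now contains a box in which the front is a family of zigzags. Pull back the resulting loose chart by the two isotopies.
\end{proof}

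The following vanishing result is well known. We recall the argument to show that it applies to singular sets and to spectra.

\begin{proposition}\label{prop:known}
Let $Y\subseteq J^1\RR^N$ be closed, thin and proper over $\RR^N$, and let $R$ be a loose chart for $Y$. Then $\msif(F)$ is disjoint from the interior of $R$ for every $F\in\Sh_Y(\RR^{N+1})$.
\end{proposition}

\begin{proof}
Choose a point of $Y$ in the interior of $R$ but outside a smaller loose chart, and apply Lemma \ref{lem:normal} to it. Near this point, replace the flat sheet by a formally isotopic one whose front contains a small family of zigzags. A stabilization along a submanifold of Euler characteristic zero has this effect. By Murphy's $h$-principle, in its relative form, this change is realized by a compactly supported contact isotopy \cite{Mu1}. Transport $F$ by that isotopy.

A vertical segment crossing a zigzag gives three consecutive maps between stalks of $F$. The two cusps force both twofold composites to be invertible, so all three maps are invertible \cite[Proposition 5.8]{STZ}. Thus the zigzag is not in $\msif(F)$. We conclude by local constancy.
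\end{proof}

\section{Wrapping by generating families}\label{sec:wrap}

Kuo \cite{Ku} showed that the left adjoint of $\Sh_Z\hookrightarrow\Sh$ is a colimit over positive isotopies in the complement of $Z$; see also \cite[Section 3.3]{KL2}. In this section we carry out such a wrapping with explicit functions. This turns the vanishing of a sheaf into a homotopy in a Euclidean space. Throughout, $Z\subseteq J^1\RR^n$ is compact.

\subsection{Sheaves of generating families}
A \emph{family} is a smooth function $g(x,y)$ on $\RR^n\times\RR^k$. A \emph{touching point} of $g$ is a point $(x,y)$ with
$$\partial_yg=0,\qquad(x,\partial_xg,g)\in Z.$$
Equivalently, it is a point where the $1$-jet of $g$ meets $Z\times\RR^k$. We say that $g$ \emph{avoids} $Z$ if it has no touching points. This is unaffected by fiberwise diffeomorphisms and by adding a nondegenerate quadratic form in new variables. We call $g$ \emph{tame} if
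$$g=A|x|^2+Q(y)+\beta(x,y),$$
where $A>0$, $Q$ is a nondegenerate quadratic form, and $\beta$ and $d\beta$ are bounded.

Let $\pr(x,y,t)=(x,t)$, let $\bS$ be the sphere spectrum, and set
$$G_g=\pr_!\bS_{\{t\leq g(x,y)\}}.$$
Then $\ms(G_g)\subseteq\{\tau\leq0\}$ by \cite[Lemma 4.4]{KL2}. An inequality $g'\leq g$ gives a restriction map $G_g\to G_{g'}$. For new variables $u\in\RR^l$ and $v\in\RR^m$, integration over $u$ and $v$ gives an equivalence
\begin{equation}\label{eq:stab}
G_{g+|u|^2-|v|^2}\simeq G_g[-l],
\end{equation}
compatible with the restriction maps.

The sheaf $G_g$ is the cofiber of $\pr_!\bS_{\{g<t\}}\to\pr_!\bS$, and constant sheaves have no compactly supported cohomology on a lens or a half-open interval. Atiyah duality on open subsets of Euclidean space therefore gives
\begin{align}
\Gamma_c(L;G_g)&\simeq\Sigma^\infty\big(\{g<h_1\}/\{g<h_0\}\big)[-n-k],\label{eq:lens}\\
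\Gamma_c(\{0\}\times[a,b);G_g)&\simeq\Sigma^\infty\big(X_g(b)/X_g(a)\big)[-k].\label{eq:stalk}
\end{align}
Here $X_g(t)=\{y\mid g(0,y)<t\}$, and quotients are homotopy cofibers. Under these equivalences the restriction maps correspond to inclusions of sublevel sets.

\subsection{Elementary wrappings}
The formula in the next proof is a form of the composition formula of Chaperon and Chekanov \cite{Cha,Che}. What matters is that the constants do not depend on $g$.

\begin{lemma}\label{lem:step}
Let $H\colon J^1\RR^n\to[0,1]$ be smooth, with compact support disjoint from $Z$. There is $s_H>0$ with the following property. For every tame family $g$ avoiding $Z$, there is a smooth compactly supported function $b(x,y,u,v)\geq0$, with $u,v\in\RR^n$, such that the tame families
$$g^s=g(x,y)+u\cdot v-s\,b$$
satisfy:
\begin{enumerate}
\item $g^s$ avoids $Z$ for $0\leq s\leq s_H$.
\item Let $q$ be an interior point of $\{H=1\}$. There are $\rho,\delta>0$, depending only on $H$ and $q$, such that $\Gamma_c(L;G_{g^0})\to\Gamma_c(L;G_{g^{s_H}})$ is null for every lens $L$ which is $(\rho,\delta)$-close to $q$.
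\end{enumerate}
\end{lemma}

\begin{proof}
Use the fiber coordinates $y$, $x'=x-u$ and $\xi=v+\int_0^1\partial_xg(x-ru,y)\,dr$. In these coordinates $g^0=g(x',y)+\xi\cdot u$. Choose $R$ with $|\partial_yg|\geq1$ for $|y|\geq R$. Choose compactly supported cutoffs $\psi_1(u)$ and $\psi_2(y)$ with values in $[0,1]$, equal to $1$ for $|u|\leq1$ and $|y|\leq R+2$ respectively, and with $|d\psi_2|\leq1$. Put
$$b=H\big(x',\xi,g(x',y)\big)\,\psi_1(u)\,\psi_2(y).$$

(1) Assume $s<1/2$ and $s\|dH\|_\infty<1/2$, and consider a fiberwise critical point of $g^s$. Differentiating in $\xi$ gives $|u|<1/2$. Differentiating in $y$ then gives $(1-s\psi_2H_t)\,\partial_yg=sH\,d\psi_2$. Hence $|\partial_yg|<1$, and so $|y|<R$. Both cutoffs are thus equal to $1$ near the point, and the critical point equations read
$$\partial_yg(x',y)=0,\qquad u=sH_\xi,\qquad\xi=(1-sH_t)\,\partial_xg(x',y)-sH_x.$$
The $1$-jet of $g^s$ in $x$ is
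$$\big(x'+sH_\xi,\ \xi,\ g(x',y)+s\,\xi\cdot H_\xi-sH\big).$$
If $(x',\xi,g(x',y))\notin\operatorname{supp}H$, this is the $1$-jet of $g$ at a fiberwise critical point, so it is not in $Z$. Otherwise its distance to $\operatorname{supp}H$ is at most $s$ times a constant depending only on $H$. This determines $s_H$.

(2) Let $q=(x_0,\xi_0,t_0)$. Choose $\rho$ such that $H=1$ wherever $|x-x_0|$, $|\xi-\xi_0|$ and $|t-t_0|$ are at most $2\rho$. Let $L$ be $(\rho,\delta)$-close to $q$. On the total space, with coordinates $(x',y,u,\xi)$, set
$$\varphi_i=g(x',y)+\xi\cdot u-h_i(x'+u).$$
Then $\varphi_1\leq\varphi_0\leq\varphi_1+2\delta$. We deform the total space by three consecutive flows, each for time one.
\begin{enumerate}
\item[(a)] Move $\xi$ with velocity $-u$. This lowers both $\varphi_i$ by $|u|^2$.
\item[(b)] Move $u$ in the direction $-(\xi-\xi_0)$. The speed is at most $\sqrt\delta$ and depends only on $\xi$. It is $0$ for $|\xi-\xi_0|\leq\rho$ and $\sqrt\delta$ for $|\xi-\xi_0|\geq2\rho$. By the Lipschitz bound neither $\varphi_i$ increases, and both drop by at least $\rho\sqrt\delta$ if $|\xi-\xi_0|\geq2\rho$.
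\item[(c)] Move $y$ in the direction $-\partial_yg(x',y)$. The speed is at most $1$. It is $0$ for $|y|\leq R$ and $1$ for $|y|\geq R+1$. Neither $\varphi_i$ increases, and both drop by at least $1$ if $|y|\geq R+2$ at the end.
\end{enumerate}
This is a homotopy of self-maps of the pair $(\{\varphi_1<0\},\{\varphi_0<0\})$.

Consider a point of $\{\varphi_1<0\}$ whose final position is not in $\{\varphi_0<0\}$. Along its path $\varphi_1$ has dropped by less than $2\delta$. For small $\delta$ the final position therefore satisfies
$$|u|\leq3\sqrt\delta,\qquad|\xi-\xi_0|<2\rho,\qquad|y|<R+2.$$
It also satisfies $(x'+u,g^0)\in L$. If $\delta$ is small in terms of $\rho$ and $\xi_0$, these conditions give $b=1$. If also $2\delta<s_H$, then $g^{s_H}=g^0-s_H<h_0$ at this position.

Thus the inclusion of $(\{g^0<h_1\},\{g^0<h_0\})$ into $(\{g^{s_H}<h_1\},\{g^{s_H}<h_0\})$ is homotopic, as a map of pairs, to a map into the smaller subspace. We conclude by \eqref{eq:lens}.
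\end{proof}

\subsection{Realizing the nullhomotopy}\label{sec:null}
From now until the proof of Theorem \ref{thm:main} is complete, $Z$ and $p$ are in the position \eqref{eq:normal}. Fix $T$ such that $|x|,|\xi|,|t|<T$ on $Z$, and put $A_0=\max\{1,\,T/(2r_0),\,T^2/(4\eps)\}$. Let $A\geq A_0$. Where the function $A|x|^2+v$ has slope less than $T$, we have $|x|\leq r_0$ and $A|x|^2\leq\eps$. This gives the following fact.
\begin{equation}\label{eq:steep}
\parbox{0.85\textwidth}{If $A\geq A_0$, and $|v|\leq9\eps$ or $v\leq-T-\eps$, then the $1$-jet of $A|x|^2+v$ meets $Z$ only when $v=0$, and then only at $p$.}
\end{equation}

Fix a Morse function $\gamma(c_0)$ on $\RR$, equal to $c_0^2$ outside a compact set, with exactly three critical points. These are a minimum of value less than $-T-1$, a local maximum of value $5\eps$, and a local minimum of value $0$. For $c=(c_0,c')\in\RR\times\RR^{j-1}$ and $0<\eta<5\eps$, let $C_\eta$ be the component of $\{\gamma(c_0)-|c'|^2\geq\eta\}$ containing the local maximum. It is a closed $j$-disc.

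\begin{proposition}\label{prop:null}
Suppose that no sheaf in $\Sh_Z(\RR^{n+1})$ has $p$ in its microsupport. Then, for some $j\geq2$ and $l\geq0$, with fiber variables $y=(c,z)\in\RR^j\times\RR^l$, there are:
\begin{enumerate}
\item a smooth path $g_s$, $s\in[0,1]$, of families avoiding $Z$, with $g_s-g_0$ and its differential uniformly bounded, and
$$g_s\leq g_0=A_0|x|^2+|z|^2+\gamma(c_0)-|c'|^2-4\eps;$$
\item a smooth homotopy $e_s\colon\RR^j\to\RR^j\times\RR^l$, with $e_s(c)=(c,0)$ if $s=0$ or $c\notin C_\eps$, such that
$$g_1(0,e_s(c))<2\eps\quad\text{and}\quad g_1(0,e_1(c))<-2\eps\qquad\text{for }c\in C_\eps,\ s\in[0,1].$$
\end{enumerate}
\end{proposition}

\begin{proof}
The family $g^{(0)}=A_0|x|^2+\gamma(c_0)-4\eps$ is tame, and it avoids $Z$ by \eqref{eq:steep}. Choose countably many functions $H$ as in Lemma \ref{lem:step}, such that the interiors of the sets $\{H=1\}$ cover $J^1\RR^n\setminus Z$. Arrange them in a sequence in which each occurs infinitely often. Applying the lemma successively, we obtain tame families $g^{(i)}$ avoiding $Z$. By \eqref{eq:stab}, the sheaves $G_i=G_{g^{(i)}}[ni]$ form a direct system. Let $G=\colim_iG_i$.

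Let $q\in J^1\RR^n\setminus Z$. For suitable $\rho,\delta$ and every lens $L$ which is $(\rho,\delta)$-close to $q$, infinitely many maps of the system $\Gamma_c(L;G_i)$ are null. So $\Gamma_c(L;G)=0$, and $q\notin\msif(G)$ by Lemma \ref{lem:lens}. Since $\ms(G)\subseteq\{\tau\leq0\}$, we get $\msif(G)\subseteq Z\cup\{\tau=0\}$. By Lemma \ref{lem:horizontal} and the hypothesis, $p\notin\msif(G)$.

By \eqref{eq:normal}, $\ms(G)\subseteq\{\tau=0\}$ over a neighborhood of the segment $\{0\}\times[-3\eps,3\eps]$. So $G$ is constant on this segment. For $I=\{0\}\times[-2\eps,2\eps)$ we obtain
$$\colim_i\Gamma_c(I;G_i)=\Gamma_c(I;G)=0.$$
The spectrum $\Gamma_c(I;G_0)$ is finite by \eqref{eq:stalk}. Hence $\Gamma_c(I;G_0)\to\Gamma_c(I;G_i)$ is null for some $i$.

Concatenate the first $i$ paths given by Lemma \ref{lem:step}, adding to each the quadratic forms of the later steps. Add a further term $-|v|^2$ with $v\in\RR^m$, and diagonalize the quadratic forms. This gives a path $g_s$ as in (1), with $j=1+ni+m$. By \eqref{eq:stab} and \eqref{eq:stalk}, the inclusion
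$$\big(X_{g_0}(2\eps),X_{g_0}(-2\eps)\big)\longrightarrow\big(X_{g_1}(2\eps),X_{g_1}(-2\eps)\big)=:(X_+,X_-)$$
is stably null on homotopy cofibers. The disc $(C_\eps,\partial C_\eps)\times\{0\}$ lies in the first pair. So its class in $\pi_j(X_+,X_-)$ maps to zero in $\pi_j^s(X_+/X_-)$.

Adding $-|v|^2$ replaces each sublevel set, up to homotopy, by its join with $S^{m-1}$. Hence $X_+$, $X_-$ and the pair $(X_+,X_-)$ are $(m-2)$-connected. By the Blakers--Massey and Freudenthal theorems, $\pi_j(X_+,X_-)\to\pi_j^s(X_+/X_-)$ is an isomorphism when $j\leq2m-4$. This holds for $m\geq ni+5$. For such $m$, the disc can be deformed in $X_+$, relative to its boundary, into $X_-$. Both sets are open, so we may take the deformation smooth and stationary near the boundary. Extend it by the inclusion outside $C_\eps$ to obtain $e_s$.
\end{proof}

\section{Zigzags and stable looseness}\label{sec:zigzag}

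We first reduce stable looseness to the existence of a path of functions with two cusps. We then build this path from Proposition \ref{prop:null}.

\subsection{A criterion by Cerf diagrams}
By a \emph{birth} or \emph{death} we mean the generic bifurcation of a path of functions, in which two critical points of adjacent indices appear or disappear \cite{Ce}.

\begin{proposition}\label{prop:criterion}
Let $f_a$ be a smooth path of families, defined for $a$ in a neighborhood of $[0,1]$ and tending to $+\infty$ at infinity uniformly in $a$. Let $t\colon[0,1]\to(-1,1)$ be continuous. Suppose that:
\begin{enumerate}
\item for each $a\in[0,1]$, the family $f_a-t(a)$ has exactly one touching point, and it lies over $p$, so that it is a critical point of $f_a$ with value $t(a)$;
\item this critical point is nondegenerate for $0<a<1$;
\item it appears in a birth at $a=0$ as the higher of the two critical points, and disappears in a death at $a=1$ as the lower of the two.
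\end{enumerate}
Then $Z$ is stably loose at $p$.
\end{proposition}

\begin{proof}
Write $w=(x,y)\in\RR^N$, with dual coordinate $\omega$. The hypotheses only involve $f_a$ on $\{f_a<T+1\}$. Interpolating with $|w|^2$ where both functions exceed $T+1$, we may assume that $f_a=|w|^2$ outside a fixed compact set. We may also assume that $f_a$ is defined for all $a\in\RR$.

We apply two contactomorphisms of $J^1(\RR^N\times\RR)$ to $Z\times\RR^{N-n+1}$. The first subtracts the $1$-jet of $f_a(w)-|w|^2$. The second is
$$(w,\omega,t)\longmapsto(w-\omega/2,\ \omega,\ t-|\omega|^2/4),$$
and it fixes $a$ and its dual coordinate. Let $Y$ be the image. A point with coordinates $(w,\omega,a,t)$ is sent to a point over
$$w_0=\tfrac12\big(\partial_wf_a-\omega\big),\qquad a,\qquad t_0=t-f_a(w)+2w_0\cdot w-|w_0|^2.$$
As $w_0-w$ is bounded, $Y$ is proper over $\RR^N\times\RR$. The points of $Y$ over $(0,a,-t(a))$ correspond to the touching points of $f_a-t(a)$.

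Let $\Gamma=\{(0,a,-t(a))\mid0\leq a\leq1\}$, and let $U$ be a neighborhood of $p$ in $Z$, contained in the zero section. By (1) and properness, all points of $Y$ over a small neighborhood of $\Gamma$ come from points of $U\times\RR^{N-n+1}$ near the given touching points. There $\omega=0$ and $t=0$. So this part of $Y$ is the Legendrian generated by
$$-\big(f_a(w)-2w_0\cdot w+|w_0|^2\big),$$
with base variables $(w_0,a)$ and fiber variable $w$.

By (2) its front is a single smooth graph near the interior of $\Gamma$. By (3) and the normal form of a birth, it has a cusp edge at each end, lying over a hypersurface transverse to the $a$-direction. Because of the minus sign, the second sheet lies above at $a=0$ and below at $a=1$. Lemma \ref{lem:stretch} gives the loose chart.
\end{proof}

\subsection{Construction of the two cusps}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $(2)\Rightarrow(1)$, pull back a sheaf to $\RR^{n+k+1}$ and apply Proposition \ref{prop:known}, with $U$ a connected neighborhood of $p$ in the regular locus.

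Assume (1). Both conditions are invariant under the changes made in Lemma \ref{lem:normal}, so we are in the situation of Section \ref{sec:null}. Take $g_s$ and $e_s$ from Proposition \ref{prop:null}.

\smallskip
\emph{Step 1: making the families proper.} Let $\theta$ be smooth and convex, with $\theta=0$ on $(-\infty,R^2]$ and $\theta'=2$ on $[R^2+1,\infty)$. Put
$$\hat g_s=g_s+\theta(|c'|^2),\qquad\kappa(c)=\gamma(c_0)-|c'|^2+\theta(|c'|^2).$$
These functions tend to $+\infty$ at infinity, and $\hat g_s\leq\hat g_0=A_0|x|^2+|z|^2+\kappa-4\eps$.

For large $R$, the family $\hat g_s$ avoids $Z$. Indeed, at a touching point $x$, $c_0$ and $z$ are bounded independently of $R$ and $s$. If $|c'|\leq R$, it would be a touching point of $g_s$. If $|c'|^2\geq R^2+1$, the derivative in $c'$ is $2c'$ plus a bounded term, so it is nonzero. In between, the value is at most $-R^2$ plus a bounded term, so it is below $-T$.

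We also take $R$ so large that all $e_s(C_\eps)$ lie in $\{|c'|<R\}$, and that the critical values of $\kappa$ other than $0$ and $5\eps$ are below $-T-1$. Fix $0<\delta<\eps$ such that $\hat g_1-t$ avoids $Z$ for all $|t|\leq\delta$. This is possible because $\hat g_1$ is proper and $Z$ is compact.

\smallskip
\emph{Step 2: a death.} The function $\kappa$ has a critical point of index $j-1$ and value $0$, and one of index $j$ and value $5\eps$. They are joined by a single transverse gradient line, along the $c_0$-axis. We define a path $\kappa_\sigma$ that cancels them.

To obtain $\kappa_0$, compose $\kappa$ on $C_{\delta/4}$ with a diffeomorphism of $[\delta/4,5\eps]$ which is the identity near $\delta/4$, lowers no value, and takes $\eps$ to $2\eps$. Then deform this reparametrization, keeping its derivative positive, until the maximum has been lowered to $\delta/2$. Finally, cancel the two critical points inside the compact cobordism where the values lie in $[-\delta,\delta]$, by Morse's cancellation theorem \cite{Ce,La}. This creates no other critical points, keeps the values there in $[-\delta,\delta]$, and keeps the two critical values distinct until the death. By construction,
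\begin{equation}\label{eq:kappa}
\kappa_0\geq\kappa,\qquad\kappa_0\geq2\eps\ \text{ and }\ \kappa_\sigma\geq-\eps\ \text{ on }C_\eps,\qquad\kappa_\sigma\geq\kappa-2\eps\ \text{ off }C_\eps.
\end{equation}
The compact set $K=\{\kappa_\sigma\leq T+1\}$ does not depend on $\sigma$.

\smallskip
\emph{Step 3: realizing the homotopy by diffeomorphisms.} For $c\notin C_\eps$ we have $\hat g_1(0,e_s(c))\leq\kappa(c)-4\eps$. Together with Proposition \ref{prop:null}(2) and \eqref{eq:kappa}, this gives
$$\hat g_1(0,e_s(c))<\kappa_0(c),\qquad\hat g_1(0,e_1(c))<\kappa_\sigma(c)$$
for all $c$, $s$ and $\sigma$.

Introduce variables $z'\in\RR^j$ and add $|z'|^2$ to every $\hat g_s$. Let $\nu>0$. Starting from the identity of the fiber, first run the shears $z'\mapsto z'+s\nu c$ for $s\in[0,1]$. Then compose the result with the shears
$$(c,z)\longmapsto(c,z)+e_s(z'/\nu)-e_0(z'/\nu),\qquad s\in[0,1].$$
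In the second half, the point $(c,0,0)$ is sent to $(e_s(c),\nu c)$. Call the whole path of diffeomorphisms $\phi_s$, $s\in[0,1]$, and from now on count $z'$ among the variables $z$. Since $K$ is compact, for small $\nu$ we have
\begin{equation}\label{eq:core}
\hat g_1(0,\phi_s(c,0))<\kappa_0(c),\qquad\hat g_1(0,\phi_1(c,0))<\kappa_\sigma(c)\qquad\text{for }c\in K.
\end{equation}

\smallskip
\emph{Step 4: a path of pairs.} For $A\geq A_0$ put $d_\sigma=A(|x|^2+|z|^2)+\kappa_\sigma(c)$. Starting from $(g,d)=(\hat g_0,\hat g_0+4\eps)$, we move a pair of families in four stages.
\begin{enumerate}
\item[(a)] Raise $d$ linearly to $d_0$.
\item[(b)] Move $g$ through the families $\hat g_s$.
\item[(c)] Move $g$ through the families $\hat g_1(x,\phi_s(y))$.
\item[(d)] Move $d$ through the families $d_\sigma$.
\end{enumerate}
For large $A$ we have, throughout this path,
\begin{equation}\label{eq:order}
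g<d\quad\text{on}\quad\{d\leq T+1\}.
\end{equation}
In (a) and (b) this holds because $g\leq\hat g_0<d$ everywhere. In (c) and (d) it follows from \eqref{eq:core} by compactness, since $\{d_\sigma\leq T+1\}$ shrinks to $\{x=0,\ z=0,\ c\in K\}$ as $A\to\infty$.

Let the level $t$ be $0$ in (a), (b) and (c). In (d) let it be the lower of the two critical values being cancelled, so that $|t|\leq\delta$. Then $g-t$ always avoids $Z$, by Step 1. By \eqref{eq:steep}, $d-t$ has exactly one touching point, and it lies over $p$. It is a nondegenerate critical point of $d$ until it dies, as the lower point of a pair.

\smallskip
\emph{Step 5: the mapping cone.} Let $\chi\colon\RR\to[0,1]$ be an even Morse function whose only critical points are a maximum $\chi(0)=1$ and two minima $\chi(\pm1)=0$. Let $\vartheta$ be a smooth, even and proper function, zero on $[-2,2]$ and nondecreasing on $[0,\infty)$. With one more fiber variable $r$, set
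$$f=g+\chi(r)(d-g)+\vartheta(r).$$
This tends to $+\infty$ at infinity. Where $f\leq T+1$ we have $\min(g,d)\leq T+1$, and so $g<d$ by \eqref{eq:order}. There $\partial_rf=\chi'(d-g)+\vartheta'$ vanishes only for $r=0$, where $f=d$, and for $r=\pm1$, where $f=g$.

Hence the only touching point of $f-t$ is that of $d-t$. Near it, $f$ is $d-r^2$ after a change of the variable $r$. So this critical point is nondegenerate until it dies, as the lower point of a pair.

\smallskip
\emph{Step 6: a birth.} At the start of the path, $f=\hat g_0+\rho(r)$ with $\rho=4\eps\chi+\vartheta$. The function $\rho$ has two minima of value $0$ and one maximum of value $4\eps$. We extend the path backwards by raising the right-hand minimum until it cancels the maximum. We do this keeping the value $M$ of the maximum within $\eps/2$ of $4\eps$, and we take the level to be $t=M-4\eps$.

Let $m\in[0,M]$ be the value of the right-hand minimum. The fiberwise critical values of $f-A_0|x|^2$ are
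$$-4\eps,\quad m-4\eps,\quad M-4\eps,\quad\eps,\quad m+\eps,\quad M+\eps,$$
together with values below $-T-1+\eps$. By \eqref{eq:steep}, $f-t$ again has exactly one touching point. Read forwards, this point is born as the higher point of a pair.

After a reparametrization that makes the concatenation smooth, the path $f$ and the level $t$ satisfy the hypotheses of Proposition \ref{prop:criterion}. Hence $Z$ is stably loose at $p$.
\end{proof}

\subsection{Smooth Legendrians and change of coefficients}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Assume (1), and apply Theorem \ref{thm:main} to a point of each component. Take $k$ large enough for all of them. Translations in $\RR^k$ make the loose charts disjoint. Conversely, if $\Lambda\times\RR^k$ is a loose link, Proposition \ref{prop:known} shows that every sheaf in $\Sh_\Lambda(\RR^{n+1})$ has empty microsupport at infinity.
\end{proof}

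\begin{proof}[Proof of Corollary \ref{cor:isotopy}]
A chart $\RR^k\subseteq N$ embeds $J^1\RR^{n+k}$ in $J^1(\RR^n\times N)$. So both products are loose links for large $k=\dim N$. They are formally isotopic, and hence Legendrian isotopic by \cite{Mu1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chromatic}]
Put $Z$ in the position \eqref{eq:normal}. The microstalk $\mu_p$ is then the cone of a map between sections over two small balls disjoint from the front. So it preserves limits and colimits on $\Sh_Z(\RR^{n+1})$, and it is corepresented by an object $P$. Condition (1) says that the ring spectrum $\mathcal R=\operatorname{End}(P)=\mu_p(P)$ is zero.

For a ring spectrum $E$, the sheaf of $E$-modules $E\otimes P$ lies in $\Sh_Z(\RR^{n+1})$ and has microstalk $E\otimes\mathcal R$. Suppose this vanishes for $E=MU$. Then the unit of $\mathcal R$ is nilpotent by \cite{DHS}, so $\mathcal R=0$. If it vanishes for all Morava $K$-theories, the unit is nilpotent after localizing at each prime by \cite[Theorem 3]{HS}, and again $\mathcal R=0$.
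\end{proof}

\section{Microsheaves and flexible Weinstein manifolds}\label{sec:weinstein}

We now apply Theorem \ref{thm:main} to cores. As usual, we perturb Weinstein structures so that the core is subanalytic \cite{GPS} and no trajectory joins two critical points of top index. The core of each critical handle is then an open smooth piece of the whole core.

\subsection{Embedding the core}
We give $T^*S^j$ the Weinstein structure with two critical points, obtained by attaching a handle to $\CC^j$ along $S^{j-1}=\partial_\infty\RR^j$. Let $\dim X=2n$. Then $X\times T^*S^j$ is obtained from $X\times\CC^j$ by attaching one \emph{upper handle} of index $i+j$ for each handle of $X$ of index $i$. The stable manifolds of the upper handles meet the contact boundary of $X\times\CC^j$ in the strata of
$$Z_j=\partial_\infty(\core_X\times\RR^j)\cong\core_X\times S^{j-1}.$$
This compact thin set is the core of a Weinstein hypersurface $X\times T^*S^{j-1}$.

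\begin{lemma}\label{lem:ball}
Let $X$ be framed and $j\geq n+3$. One can attach subcritical handles to $X\times\CC^j$, away from $Z_j$ and extending the framing, so that the result $B$ is deformation equivalent to $\CC^{n+j}$. If $X$ is contractible, no handles are needed.
\end{lemma}

\begin{proof}
An $n$-complex becomes contractible after attaching cells of dimension at most $n+1$. The attaching spheres have dimension at most $n$, so they are subcritical and in the stable range. The framing provides formal isotropic data for them, such that the framing extends over the handles. The $h$-principle for subcritical isotropic embeddings realizes these data \cite[Chapter 7]{CE}. By general position the spheres miss $Z_j$, which has dimension $n+j-1$.

The resulting domain is subcritical and contractible, with simply connected boundary. It is therefore a ball. It is Weinstein homotopic to the standard one, by the uniqueness theorem for flexible structures \cite[Chapter 14]{CE}.
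\end{proof}

Removing a point from $\partial_\infty B$, we regard $Z_j$ as a subset of $J^1\RR^{n+j-1}$. This space is contractible, so its polarization agrees with the one given by the framing. By the definition of microsheaves on a Weinstein manifold \cite{Sh,NS}, we have
\begin{equation}\label{eq:msh}
\msh(X)\simeq\msh_{Z_j}(\core_X\times D^{j-1})
\end{equation}
for an open disc $D^{j-1}\subseteq S^{j-1}$.

\subsection{Stable flexibility}

\begin{proof}[Proof of Theorem \ref{thm:weinstein}]
Suppose $\msh(X)=0$, and take $j$ and $B$ as in Lemma \ref{lem:ball}. By \eqref{eq:msh}, a sheaf microsupported in $Z_j$ has no microsupport on $\core_X\times D^{j-1}$. Apply Theorem \ref{thm:main} to a point of this set over the core of each critical handle of $X$. For all large $k$ we obtain loose charts for
$$Z_j\times\RR^k\subseteq J^1\RR^{n+j-1}\times T^*\RR^k,$$
one on each top stratum. Each meets no other stratum, and after translations in $\RR^k$ they are disjoint.

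The contact boundary of $B\times\CC^k$ contains $J^1\RR^{n+j-1}\times\CC^k$ as an open subset, which meets $Z_{j+k}$ in $Z_j\times\RR^k$. The radial and the canonical Liouville form on $\CC^k=T^*\RR^k$ differ by the differential of a function vanishing on $\RR^k$. Adding this function to $t$ identifies the two contact structures and fixes $Z_j\times\RR^k$. So our charts are loose charts for $Z_{j+k}\subseteq\partial_\infty(B\times\CC^k)$.

Now attach the upper handles of $X\times T^*S^{j+k}$ to $B\times\CC^k$. The result is $X\times T^*S^{j+k}$ with framed subcritical handles attached. The subcritical upper handles are attached in a small neighborhood of the lower strata of $Z_{j+k}$, so they do not disturb the charts. The attaching spheres of the critical handles then form a loose link. All other handles are subcritical, so the result is flexible.

For the converse, suppose that (2) holds for some $j$, with flexible result $W$, and that $\msh(X)\neq0$. A nonzero microsheaf on $\core_X$ pulls back to $\core_X\times S^j$, and it survives the attachment of framed subcritical handles. Microsheaves are invariant under Weinstein homotopy \cite{NS}, so $\msh(W)\neq0$. Apply Lemma \ref{lem:ball} to $W$. We obtain a hypersurface $W\times T^*S^{l-1}$ in a standard contact space, with a nonzero microsheaf on its core $Z$. Subcritical isotropics support no microsheaves, so it is nonzero on some top stratum. By the doubling theorem \cite[Theorem 4.1]{KL1}, \cite{NS}, this stratum lies in the microsupport of a sheaf microsupported in $Z\cup Z_\eta$, where $Z_\eta$ is a small Reeb push-off of $Z$.

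On the other hand, let $\Lambda\subseteq V$ be the loose attaching link of the critical handles of $W$. The contactization of the symplectization of $V$ is $V\times T^*\RR_{>0}$, and the cone over $\Lambda$ becomes $\Lambda\times\RR_{>0}$. So every top stratum of $Z$ has a loose chart in the contactization of $W\times T^*S^{l-1}$. The backward Liouville flow, lifted to the contactization, preserves $Z$ and moves the chart into a neighborhood of $Z$ disjoint from $Z_\eta$. This contradicts Proposition \ref{prop:known}.
\end{proof}

\begin{remark}
The first half of the proof works one handle at a time. Suppose that all objects of $\msh(X)$ vanish on the cores of a given set of critical handles. Then the corresponding upper handles are attached along spheres which are loose in the complement of all other attaching spheres. Thus, after stabilization and subcritical handle attachment, the handles that microsheaves do not see form a flexible cobordism.
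\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:ball}]
If $\msh(X)=0$, then $X\times T^*S^j$ is flexible up to homotopy for all large $j$. So is the subcritical manifold $\CC^n\times T^*S^j$. An orientation preserving diffeomorphism of balls identifies their domains and, up to homotopy, their almost complex structures. The uniqueness theorem for flexible structures \cite[Chapter 14]{CE} gives the deformation equivalence. The converse follows from Theorem \ref{thm:weinstein}.
\end{proof}

\end{document}
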